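\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\ov}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\z}{\zeta}
\newcommand{\ti}{\tilde}
\newcommand{\no}{\noindent}

\begin{document}
\title[Smooth conjugacies and real multipliers]{Smooth conjugacies and real multipliers of automorphisms of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\no It is an old problem to decide how much of a holomorphic dynamical system is determined by its real geometry. One form of it asks whether smoothly conjugate systems are algebraically conjugate, up to complex conjugation. Another asks whether a system with real multipliers, or with its Julia set in a real hypersurface, must be real. We answer both for automorphisms $f$ of positive entropy of a smooth complex projective surface $X$.

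Let $J$ be the support of the measure of maximal entropy of $f$. The multipliers of a point of period $n$ are the two eigenvalues of $Df^n$ there. Recall that $f$ is a {\it Kummer example} if, after contracting periodic curves, it is a finite quotient of an automorphism of a torus (see \cite{CDu}). Our results are the following.

\begin{thm}\label{A}
Let $f$ and $\ti f$ be automorphisms of smooth projective surfaces $X$ and $\ti X$, where $f$ has positive entropy and is not a Kummer example. Let $h:X\to\ti X$ be a $C^1$ diffeomorphism with $h\circ f=\ti f\circ h$. Then there is a birational map $\Psi$, from $X$ to $\ti X$ or to its complex conjugate surface, such that $\Psi\circ f=\ti f\circ\Psi$ and $\Psi=h$ at all points of $J$ where $\Psi$ is defined.
\end{thm}

\begin{thm}\label{B}
Let $f$ be an automorphism of positive entropy of a smooth projective surface $X$, and suppose that $f$ is not a Kummer example. The following are equivalent:
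\begin{enumerate}
\item[(i)] In some open set meeting $J$, all saddle periodic points have real multipliers.
\item[(ii)] A non-empty relatively open subset of $J$ lies in a real hypersurface of class $C^1$.
\item[(iii)] After finitely many blow-ups of periodic orbits, $f$ commutes with an antiholomorphic involution which fixes $J$ pointwise.
\end{enumerate}
\end{thm}

\no For K3 and Enriques surfaces $\Psi$ is an isomorphism, and no blow-ups are needed in (iii). Thus, although all K3 surfaces are diffeomorphic, the $C^1$ conjugacy class of a single such automorphism determines the surface up to complex conjugation. Three examples explain the form of the statements.

\medskip

\no{\it Example 1:} A hyperbolic matrix in $SL_2(\mathbb Z)$ acts on $E\times E$ for every elliptic curve $E$. As $E$ varies these automorphisms remain smoothly conjugate. Their multipliers are real and $J=E\times E$. So both theorems fail for Kummer examples.

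\medskip

\no{\it Example 2:} Some automorphisms of rational surfaces with positive entropy have a Siegel domain \cite{Mc}. In linearizing coordinates on it, $f$ commutes with $z\mapsto e^{i\theta(|z|^2)}z$ for every smooth real function $\theta$ with small support. So $h$ itself need not be holomorphic or antiholomorphic.

\medskip

\no{\it Example 3:} Bedford and Kim \cite{BK} found real automorphisms of rational surfaces whose entropy is attained on the real locus. These satisfy (iii).

\medskip

The models for Theorem \ref{B} are two results on rational functions. Fatou \cite{Fa} showed that a Julia set contained in a smooth curve lies in a circle. Eremenko and van Strien \cite{ES} reached the same conclusion, Latt\`es maps apart, when the repelling multipliers are real. The smooth conjugacy problem in two variables goes back to Friedland and Milnor \cite{FM}, who solved it for quadratic H\'enon maps. Cantat and Dujardin \cite{CD1} treated H\'enon maps of any degree, when the conjugacy is real analytic and some saddle has two non-real multipliers. They also studied maps with a slice of the Julia set in a smooth curve; see \cite{CD2} for the related multiplier problem. On projective surfaces, Kummer examples were characterized by the existence of an invariant foliation in \cite{CF}, and by the absolute continuity of the measure of maximal entropy in \cite{CDu}. Both results are used below. The idea of testing reality on orbits that follow homoclinic orbits comes from \cite{ES}, \cite{JX} and \cite{CD1}.

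\section{Remarks on the proofs of the theorems}

\no Let $\log d>0$ be the entropy of $f$. Let $p$ be a saddle fixed point with multipliers $|\la|>1>|\mu|$. Its unstable and stable manifolds $W^u,W^s$ are the images of injective immersions $\psi^u,\psi^s:\C\to X$ with $f\psi^u(\z)=\psi^u(\la\z)$ and $f\psi^s(\z)=\psi^s(\mu\z)$. Write $H$ for the set of transverse intersections of $W^u$ and $W^s$, including $p$, and put $H^u=(\psi^u)^{-1}(H)$, $H^s=(\psi^s)^{-1}(H)$. We use the following known facts.

\begin{enumerate}
\item[(a)] There are non-zero closed positive $(1,1)$-currents $T^\pm$ with $f^*T^\pm=d^{\pm1}T^\pm$, unique up to scalars. They have continuous local potentials. Suitably normalized, $T^+\wedge T^-$ is the unique measure of maximal entropy. It charges no curve, and $f$ has finitely many periodic curves.
\item[(b)] The saddles outside the periodic curves form a dense subset of $J$. If $p$ is one of them, then $\ov H=J$.
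\item[(c)] Let $\theta\ge0$ be a test function on $\C$ equal to $1$ on the unit disc. The currents $\Theta\mapsto d^{-n}\int\theta(\la^{-n}\z)(\psi^u)^*\Theta$ converge to a multiple of $T^-$, which is non-zero if $p$ lies on no periodic curve. The same holds for $\psi^s$, $\mu^{-1}$ and $T^+$.
\item[(d)] If an iterate of $f$ preserves a singular holomorphic foliation, or is a Kummer example, then $f$ is a Kummer example.
\end{enumerate}

\no For (a)--(c) see \cite{C1}, \cite{DS}, \cite{Du} and the survey \cite{C2}; (b) is the counterpart for projective surfaces of \cite[\S9]{BLS}. For (d) see \cite{CF} and \cite{CDu}.

{\it From now on $f$ is not a Kummer example, and $p$ is a saddle outside the periodic curves.} Passing to an iterate, we assume that $p$ is fixed.

\medskip

The involution in Theorem \ref{B} is produced by reflection. If $H^u$ and $H^s$ lie on real lines through $0$, the reflections in these lines define antiholomorphic self-maps of $W^u$ and $W^s$ that agree on $H$. Section 3 shows that such a pair extends to a neighbourhood of $p$, and that the graph of the extension is algebraic. The same argument applies to a conjugacy. Together with (d), it also shows that the stable direction cannot vary holomorphically along $W^u$. This last fact is used in Section 4 to pass from $H^u$ to $H^s$.

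Section 5 deals with real multipliers. If the homoclinic points are not collinear, we show that $f$ is affine near $p$ and along all homoclinic orbits. This cannot be excluded locally, since an affine horseshoe with real linear parts and complex translation parts has real multipliers. We exclude it by continuing the affine chart until $W^u$ crosses itself. The theorems are deduced in Section 6.

\section{Separately holomorphic sections are rational}

\no Take coordinates $(u,v)$ at $p$ in which the local unstable and stable manifolds are $\{v=0\}$ and $\{u=0\}$. Write $D_r=\{|u|,|v|<r\}$, and rescale so that $f$ is $C^1$ close to its linear part on $\ov D_1$. Fix $(x,0)\in H$ with $0<|x|<1/10$.

Consider the graphs $v=\phi(u)$ over $|u|\le1$ of sufficiently small $C^1$ norm. By the inclination lemma, for a fixed large $m$ each of them contains two small discs, near $p$ and near $(x,0)$, that $f^m$ maps onto graphs $\Gamma_0\phi$ and $\Gamma_1\phi$ of the same kind. These discs lie in $|u|\le1/8$. Define
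\[
\phi_0=0,\qquad \phi_{2j}=\Gamma_0\phi_j,\qquad \phi_{2j+1}=\Gamma_1\phi_j.
\]
The graphs of the $\phi_j$ lie in $W^u$ and will be called horizontal plaques. Vertical plaques $u=\chi_i(v)$ in $W^s$ are defined in the same way. Let $\nu$ be the $2$-adic valuation.

\begin{lem}\label{plaques}
There is $\kappa_0>0$ with the following property. For each small $r$ there is $n$, tending to infinity as $r\to0$, such that the functions $\phi_{2^nj}$, relabelled $\phi_j$, satisfy
\begin{equation}\label{sep}
|\phi_j|\le r,\qquad |\phi_j-\phi_l|\ge r^{1.05}\kappa_0^{\nu(j-l)},\qquad
\prod_{l<N,\ l\ne j}|\phi_j-\phi_l|\ge r^{1.1N}
\end{equation}
for $j\ne l$ and $j<N$ respectively. The map $j\mapsto\phi_j$ extends continuously to the $2$-adic integers $\mathbb Z_2$. The same holds for the $\chi_i$.
\end{lem}

\begin{proof}
Before relabelling, plaques with even and odd indices are a definite distance apart, because their preimages under $f^m$ are. As $f^{-m}$ is Lipschitz, $|\phi_j-\phi_l|\ge\kappa_0^{\nu(j-l)+1}$ for some $\kappa_0$. The map $\Gamma_0$ consists of $m$ steps of the local graph transform. Each step multiplies vertical distances between graphs by factors between $|\mu|^{1.01}$ and $|\mu|^{0.99}$. The least $n$ with $|\mu|^{0.99mn}\le r$ therefore gives the first two inequalities. The third follows from
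\[
\sum_{l<N,\ l\ne j}\nu(j-l)=\nu(j!)+\nu((N-1-j)!)\le N.
\]
Continuity holds because $\Gamma_0$ and $\Gamma_1$ are contractions.
\end{proof}

Let $Y\to X$ be a holomorphic fibre bundle. A {\it separately holomorphic section} $g$ is a pair of holomorphic sections $g^u,g^s$ over the Riemann surfaces $W^u,W^s$ that agree on $H$. We call $g$ {\it tame} if there are $c,C>0$ and a chart of $Y$ with this property: for all $j$ divisible by a fixed power of $2$, the values of $g$ on the parts of the $j$-th horizontal and vertical plaques in $\ov D_c$ lie in the chart and have size at most $C(j+1)^C$.

The next result is a version of the cross theorem (see \cite{Sic}) for two Cantor families of curves that need not belong to holomorphic foliations.

\begin{prop}\label{local}
Let $g$ be a tame separately holomorphic section. There is a holomorphic section $\hat g$ over a neighbourhood $U$ of $p$ that equals $g^u$ on all of $W^u\cap U$ and $g^s$ on all of $W^s\cap U$.
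\end{prop}

\begin{proof}
Take $r$ small, relabel the plaques as in Lemma \ref{plaques}, and put $\rho=r^{2/3}$. We first extend $g$ from the plaques, and for this we may treat it as a scalar function. For $|N-N'|\le1$ let
\[
P=\prod_{i<N}(u-\chi_i(v)),\qquad Q=\prod_{j<N'}(v-\phi_j(u)).
\]
The Lagrange interpolant
\[
A_{N'}(z)=\sum_{j<N'}g(z_1,\phi_j(z_1))\prod_{l<N',\ l\ne j}\frac{z_2-\phi_l(z_1)}{\phi_j(z_1)-\phi_l(z_1)}
\]
is holomorphic on $D_\rho$ and equals $g$ on the first $N'$ horizontal plaques. Define $B_N$ likewise from the vertical ones. For $z\in D_\rho$ put
\[
P_1=\frac{P(u,v)-P(z_1,v)}{u-z_1},\qquad Q_2=\frac{Q(u,v)-Q(u,z_2)}{v-z_2},
\]
\[
S=\sum_{P=Q=0}\frac{g\,P_1Q_2}{P_uQ_v-P_vQ_u}.
\]
The sum runs over points of $H$, where $g$ is unambiguous. Along a horizontal plaque $dP/du=(P_uQ_v-P_vQ_u)/Q_v$. Hence, by the residue theorem,
\[
S=\sum_{j<N'}\frac1{2\pi i}\int_{|u|=c,\ v=\phi_j(u)}
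\Big(1-\frac{P(z_1,v)}{P(u,v)}\Big)\frac{g\,Q_2}{Q_v}\,\frac{du}{u-z_1}.
\]
On the $j$-th plaque $Q_2=\prod_{l\ne j}(z_2-\phi_l(u))$, so the first term in the bracket contributes $A_{N'}(z)$. By \eqref{sep} the second contributes at most
\[
C'N^{C'}(2\rho)^{2N}(2/c)^Nr^{-1.1N}=C'N^{C'}\big(8r^{7/30}/c\big)^N.
\]
The same bound holds for $S-B_N$. Thus for small $r$ both $A_N-B_N$ and $A_{N+1}-B_N$ tend to zero geometrically. The two sequences converge on $D_\rho$ to one holomorphic function $\hat g$, which equals $g$ on all the plaques.

\medskip

We claim that $U=D_r$ has the required property. Let $\Omega$ be a component of $(\psi^u)^{-1}(D_\rho)$ such that $\Sigma=\psi^u(\Omega)$ meets $D_r$. The graphs indexed by $\mathbb Z_2$ will be called leaves. Using Haar measure, put
\[
\Xi(u,v)=\int_{\mathbb Z_2}\log|u-\chi_i(v)|\,di+\int_{\mathbb Z_2}\log|v-\phi_j(u)|\,dj.
\]
By \eqref{sep}, the set of $j$ with $|v-\phi_j(u)|<r^{1.05}\kappa_0^k/2$ has measure at most $2^{-k}$. So each integral is at least $1.1\log r$, and for small $r$
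\[
\inf_{\pa D_\rho}\Xi\ge1.1\log r+\log(\rho/2)>2\log(2r)\ge\sup_{D_r}\Xi.
\]
If $\Sigma$ met no leaf, $\Xi\circ\psi^u$ would be a bounded harmonic function on $\Omega\subsetneq\C$ violating the minimum principle. So $\Sigma$ meets a leaf.

Now $W^u$ does not cross itself. By Hurwitz's theorem, $\Sigma$ can therefore meet a horizontal leaf only by coinciding with it in $D_\rho$. In every case, then, $\Sigma$ meets a vertical leaf. It does not coincide with this leaf, which crosses $\{v=0\}$. By \cite[Lemma 6.4]{BLS}, a smooth curve with an isolated intersection with a disc crosses all nearby disjoint discs transversally, near that point. So $\Sigma$ meets the vertical plaques in a sequence of points of $H$ that accumulates in $\Sigma$. There $\hat g=g^s=g^u$, and hence $\hat g=g^u$ on $\Sigma$. The argument for $W^s$ is the same.
\end{proof}

\no The plaques accumulate on the axes. Consequently $H$ is a set of uniqueness for holomorphic functions near $p$, and $W^u$ and $W^s$ are sets of uniqueness near each of their points.

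\begin{thm}\label{rational}
Suppose that $Y$ is projective and that $f$ lifts to an automorphism of $Y$. Let $g$ be a tame, equivariant, separately holomorphic section. Assume that the Nevanlinna characteristics of $g^u\circ\psi^u$ at radius $|\la|^n$ and of $g^s\circ\psi^s$ at radius $|\mu|^{-n}$ are $O(d^n)$. Then $g$ is the restriction of an equivariant rational section.
\end{thm}

\begin{proof}
Embed $Y$ in a projective space with Fubini--Study form $\omega$. Let $Z$ be the Zariski closure of $\hat g(U)$. It is irreducible and invariant. We bound its dimension by Siegel's method \cite{Sie}.

Let $s$ be a homogeneous polynomial of degree $k$ with $s\circ\hat g\not\equiv0$. For $e>0$ the form
\[
\omega_e=k\omega+\tfrac12dd^c\log(\|s\|^2+e)
\]
is smooth and non-negative. By Jensen's formula its integral over the image of $\{|\z|\le|\la|^n\}$ under $g^u\circ\psi^u$ is at most $Ckd^n+O(1)$, with $C$ independent of $s$, $k$ and $e$. The same holds on $W^s$. Letting $n\to\infty$, Proposition \ref{local} and (c) give
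\begin{equation}\label{bezout}
\int_U(T^++T^-)\wedge\hat g^*\omega_e\le Ck.
\end{equation}

Let $\varphi$ be a potential of $T^++T^-$ on a closed ball $B\subset U$ of radius $R$ about $p$. Let $\varphi_0\ge\varphi$ be the continuous maximal plurisubharmonic function with the same boundary values \cite{BT}. As $p\in J$, we have $(dd^c\varphi)^2\ne0$, so $\varphi_0\ne\varphi$. For small $\eta>0$ the function
\[
\varphi_1=\max\big(\varphi,\ \varphi_0+\eta(|z|^2-2R^2)\big)
\]
equals $\varphi$ near $\pa B$ and satisfies $dd^c\varphi_1\ge\eta\,dd^c|z|^2$ on some ball $B'$. Stokes' theorem and \eqref{bezout} bound the mass of $\hat g^*\omega_e$ on $B'$ by $Ck$. As $e\to0$ we obtain the same bound for the area of the divisor of $s\circ\hat g$ in $B'$. By Lelong's inequality, $s\circ\hat g$ vanishes at the centre of $B'$ to order at most $Ck$. The Hilbert function of $Z$ is therefore $O(k^2)$, and $Z$ is a surface.

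\medskip

It remains to show that $Z\to X$ has degree one. Let $\pi:X_1\to X$ be the normalization of $X$ in the function field of $Z$. Then $f$ lifts to an automorphism of $X_1$ and of its minimal resolution. By (a), the current $T^-$ of the lift is the pull-back of that of $f$. As $\pi$ is finite and $X_1$ is normal, $\hat g$ determines a holomorphic section $\iota$ of $\pi$ over $U$, and $\iota(U)$ is a connected component of $\pi^{-1}(U)$.

The point $\iota(p)$ is a saddle on no periodic curve. By (c), the closure of its unstable manifold contains the support of the pull-back of $T^-$, which meets every component of $\pi^{-1}(U)$. By Proposition \ref{local}, the part of this manifold over $U$ lies in $\iota(U)$. So there is no other component, and $\deg\pi=1$.
\end{proof}

\begin{cor}\label{nofield}
No holomorphic line field along $W^u$ near $p$ coincides with the tangent direction of $W^s$ at the points of $H$. The same holds with $W^u$ and $W^s$ exchanged.
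\end{cor}

\begin{proof}
Such a field is equivariant by the identity theorem. It therefore extends to a field $g^u$ along all of $W^u$, transverse to $W^u$. With the tangent field $g^s$ of $W^s$ it forms a separately holomorphic section of $Y=\mathbb P(TX)$.

We check that this section is tame. On the $j$-th horizontal plaque $g^u$ is spanned by $\pa_v+t_j(u)(\pa_u+\phi_j'\pa_v)$ with $t_j$ holomorphic. Let $M_j=\max_{|u|\le1}|t_j|$. Equivariance gives
\[
M_{2j},\,M_{2j+1}\le C\big(1+\max_{|u|\le1/8}|t_j|\big).
\]
Fix $k$ vertical plaques in $|u|\le1/8$. They cut the $j$-th plaque in $k$ uniformly separated points, at which $t_j$ is uniformly bounded. Interpolation at these points gives $\max_{|u|\le1/8}|t_j|\le C_k+2(2/7)^kM_j$. Taking $k$ large, we get $M_{2j},M_{2j+1}\le C'+M_j/2$, so the $M_j$ are bounded. The slope $t_j/(1+t_j\phi_j')$ is then bounded on the plaques close to $\{v=0\}$. On the vertical plaques the slope is $\chi_i'$, which is bounded.

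Next, $g^u\circ\psi^u$ is spanned by a nowhere zero holomorphic vector field $V(\z)$ with $Df\,V(\z)=\mu V(\la\z)$; this normalization is obtained by a convergent product. Thus $\log\|V\|=O(\log|\z|)$ at infinity. By Jensen's formula and (c), the characteristic of $g^u\circ\psi^u$ at radius $|\la|^n$ is $O(d^n)$. For $g^s$ use $V=(\psi^s)'$. Theorem \ref{rational} now yields an invariant foliation, contrary to (d).
\end{proof}

Let $h$ be a $C^1$ conjugacy from $f$ to $\ti f$, and mark the objects attached to $\ti f$ at $h(p)$ with a tilde. By (a), $h(J)=\ti J$, so we may choose $p$ with $h(p)$ also outside the periodic curves. Write $h\psi^u=\ti\psi^uh^u$ and $h\psi^s=\ti\psi^sh^s$. Then $|\ti\la|=|\la|$, $|\ti\mu|=|\mu|$ and $\ti d=d$. Letting $n\to\infty$ in $h^u(\z)=\ti\la^nh^u(\la^{-n}\z)$ shows that $h^u$ is $\mathbb R$-linear, and so is $h^s$. We say that $h$ is {\it complex on $H^u$} if $h^u$ agrees on $H^u$ with a $\C$-linear map, and similarly for $H^s$.

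\begin{cor}\label{conj}
If $h$ is complex on $H^u$ and on $H^s$, then it agrees on $J$ with a birational map $\Psi:X\dashrightarrow\ti X$, wherever $\Psi$ is defined.
\end{cor}

\begin{proof}
Let $h^u(\z)=a\z$ on $H^u$. Put $g^u(\psi^u(\z))=\ti\psi^u(a\z)$, and define $g^s$ likewise. This is an equivariant separately holomorphic section of $X\times\ti X$, equal to $h$ on $H$. The growth condition follows from (c).

A horizontal plaque has the form $u\mapsto\psi^u(\z(u))$, with $\z(u)$ univalent on the unit disc and $\z(0)\in H^u$. On it
\[
g^u=h\circ\psi^u\Big(\z(0)+(h^u)^{-1}\big(a(\z(u)-\z(0))\big)\Big).
\]
By Koebe's theorem there is $c>0$, independent of the plaque, such that for $|u|\le c$ the argument of $\psi^u$ lies in the range of $\z$. So $g^u$ takes values in $h(\ov D_1)$, which we may assume to lie in a chart. Hence $g$ is tame, and Theorem \ref{rational} gives a rational map $\Psi$. The same construction for $h^{-1}$ gives its inverse, because $H$ is a set of uniqueness near $p$. Finally, $\ov H=J$.
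\end{proof}

\section{Orbits that pass near $p$}

\no Call $u^iv^j$ resonant if $\la^i\mu^j=1$ and $(i,j)\ne(0,0)$. For every $K$ there are holomorphic coordinates, which we call normal, in which
\[
f(u,v)=(\la u\,e^{P_1},\ \mu v\,e^{P_2}),
\]
where $P_1,P_2$ are sums of resonant monomials modulo $(uv)^K$. This is Dulac's normal form. To obtain it, linearize $f$ on the axes, and remove in turn the non-resonant terms of the form $(uv)^k(\varphi_1(u)+\varphi_2(v))$. For fixed $k$ the non-zero divisors that occur are bounded away from zero.

If this process ever leaves a resonant term, let $w=u^{m_1}v^{m_2}$ be the lowest one, and $(c_1,c_2)\ne(0,0)$ its coefficients in $P_1,P_2$. In either case $K$ is then fixed as large as needed. Put
\[
\ep=\la^{-n},\qquad\de=\mu^n.
\]
For small $U,V$ there is a unique orbit of length $n$ in the chart that goes from a point $(\xi,V)$ to a point $(U,\eta)$. Its $k$-th point is $(\la^{k-n}U,\mu^kV)$ up to exponentially small relative errors. Summing $P_1$ and $P_2$ along it gives
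\begin{equation}\label{pass}
\begin{aligned}
\xi&=\ep U\big(1-nc_1\ep^{m_1}U^{m_1}V^{m_2}+o(\ep^{m_1})\big),\\
\eta&=\de V\big(1+nc_2\ep^{m_1}U^{m_1}V^{m_2}+o(\ep^{m_1})\big).
\end{aligned}
\end{equation}
Here $\ep^{m_1}=\de^{m_2}$. If there is no resonant term, both brackets are $1+O(n\vartheta^{Kn})$ with $\vartheta=\max(|\la|^{-1},|\mu|)$. For large $K$ this error is negligible in all that follows, and we omit it. The errors are holomorphic in $(U,V)$, so they may be differentiated.

\medskip

A {\it transition} $\tau$ is the germ of a positive iterate of $f$ that takes a point $(x,0)\in H\setminus\{p\}$ of the chart to a point $(0,y)$ of the chart. The values of $x=x(\tau)$ and $y=y(\tau)$ are, up to constant factors, the small non-zero elements of $H^u$ and $H^s$. By transversality $\tau$ can be written in the cross form of Shilnikov \cite{Sh}:
\[
\tau(F(u,v),v)=(u,G(u,v)),\qquad F_u(0)G_v(0)\ne0.
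\]
Expand
\[
F(0,v)=x+\sum_{l\ge1}a_lv^l,\qquad G(u,0)=y+\sum_{k\ge1}b_ku^k.
\]
These are the branches of $W^s$ at $(x,0)$ and of $W^u$ at $(0,y)$. By Corollary \ref{nofield}, for all $c\in\C$ and all integers $k\ge0$,
\begin{equation}\label{indep}
a_1\not\equiv cx^k,\qquad b_1\not\equiv cy^k
\end{equation}
as functions of $\tau$.

Given transitions $\tau_1,\tau_2$ and a large $n$, there is a transition $\tau_2f^n\tau_1$ with cross form $F^1(\xi,v)$, $G^2(u,\eta)$. Here $\xi,\eta$ solve \eqref{pass} with
\begin{equation}\label{comp}
U=F^2(u,\eta),\qquad V=G^1(\xi,v).
\end{equation}
{\it In formulas for such a composition, $x$ and $a_l$ are evaluated at $\tau_2$, while $y$ and $b_k$ are evaluated at $\tau_1$.}

Similarly, $f^n\tau$ has a saddle fixed point that tends to $(x,0)$, with eigendirections tending to the tangents of $W^u$ and $W^s$ there. Computing the trace and determinant from the cross form gives its multipliers:
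\begin{equation}\label{mult}
\la^n\big(F_u(0)^{-1}+o(1)\big),\qquad \mu^n\big(G_v(0)+o(1)\big).
\end{equation}

\begin{lem}\label{both}
A $C^1$ conjugacy is complex on $H^u$ if and only if it is complex on $H^s$.
\end{lem}

\begin{proof}
The conjugacy matches the transitions of $f$ and $\ti f$ near the saddles, and also their compositions. Suppose it is complex on $H^u$ but not on $H^s$. After scaling, $\ti x=x$ and $\ti\la=\la$, while $y$ and $\ti y$ are linearly independent functions of $\tau$.

Define $k>1$ by $|\la|^{k-1}|\mu|=1$. Terms containing $x^k$ are to be omitted if $k$ is not an integer. From \eqref{pass} and \eqref{comp},
\[
x(\tau_2f^n\tau_1)=F^1(\ep x,0)+\ep\de F^1_u(0)\,y\,(a_1-ncx^k)+o(\ep\de),
\]
where $c=c_1$ if $m_2=1$, and $c=0$ otherwise. Subtract the same formula for $\ti f$. The power series $(F^1-\ti F^1)(\ep x,0)$ is then $O(n\ep\de)$, so it equals $e(\tau_1)(\ep x)^k+o(\ep\de)$ for some number $e(\tau_1)$. In particular $F^1_u(0)=\ti F^1_u(0)$.

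Divide by $|\ep\de|$, and let $n\to\infty$ along a sequence on which the arguments of $\ep,\de,\ti\de$ tend to zero. The terms with the factor $n$ give $cy=\ti c\ti y$, so $c=\ti c=0$. What remains is
\[
ya_1-\ti y\ti a_1=-e(\tau_1)x^k/F_u^1(0).
\]
Choose two transitions $\tau_1$ with independent vectors $(y,\ti y)$ and solve for $a_1$. It is a constant multiple of $x^k$, contrary to \eqref{indep}. For the converse replace $f$ by $f^{-1}$.
\end{proof}

\no The identity map from $X$ to its complex conjugate surface $\ov X$ is a conjugacy. It is complex on $H^u$ exactly when $H^u$ lies on a real line through $0$; we then call $H^u$ {\it collinear}. Thus $H^u$ is collinear if and only if $H^s$ is.

\section{Real multipliers force the homoclinic points to be collinear}

\begin{prop}\label{real}
Suppose that $\la,\mu$ are real, and that for each transition the multipliers \eqref{mult} are real for all large $n$. Then $H^u$ and $H^s$ are collinear.
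\end{prop}

\no Throughout this section we assume that neither set is collinear, and seek a contradiction. Replacing $f$ by $f^{\pm2}$, we may suppose that
\[
\la=e^s,\qquad\mu=e^{-t},\qquad0<s\le t.
\]
By \eqref{mult}, $F_u(0)$ and $G_v(0)$ are real for every transition, in any normal coordinates.

\subsection{Differentiating functions of a transition}
For transitions $\tau,\tau_*$ put
\[
\Delta=x(\tau_*f^n\tau)-x(\tau)=\ep F_u(0)\,x(\tau_*)+o(\ep),
\]
where $F$ belongs to $\tau$. Call a function $E$ of transitions differentiable in $x$ if
\[
E(\tau_*f^n\tau)=E(\tau)+\pa_xE(\tau)\,\Delta+\ov\pa_xE(\tau)\,\ov\Delta+o(\ep)
\]
for all $\tau$ and $\tau_*$. Since $H^u$ is not collinear, the two coefficients are unique and obey the usual rules. If $\ov\pa_xE=0$, we call $E$ holomorphic in $x$. {\it A real valued function that is holomorphic in $x$ has $\pa_xE=0$.} The same notions in $y$ are defined using $\tau f^n\tau_*$.

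Suppose that a resonant term $w$ is present, with $c_1\ne0$. By \eqref{pass} and \eqref{comp}, the value of $\log(F_u(0)/\ep)$ for $\tau_2f^n\tau_1$ is a convergent power series in $(\ep,\de)$ plus
\[
-n(m_1+1)c_1\ep^{m_1}x^{m_1}y^{m_2}+o(\ep^{m_1}).
\]
The imaginary part of the total is eventually constant. That of the series is a sum of pure exponentials in $n$, and cannot cancel a term of size $n\ep^{m_1}$. So $c_1x^{m_1}y^{m_2}$ is always real, which is impossible because its $x$-derivative is not zero. If $c_2\ne0$, use $G_v$ instead. Hence there is no resonant term.

Let $Z$ stand for either $F_u$ or $G_v$, and expand
\[
\log\frac{Z(u,0)}{Z(0)}=\alpha(u)=\sum_{i\ge1}\alpha_iu^i,\qquad
\log\frac{Z(0,v)}{Z(0)}=\gamma(v)=\sum_{j\ge1}\gamma_jv^j.
\]
A superscript $F$ or $G$ will indicate the choice of $Z$ when needed. We now have $\xi=\ep F^2(u,\eta)$ and $\eta=\de G^1(\xi,v)$. Differentiation shows that the function $Z$ of $\tau_2f^n\tau_1$ is $\ep$ or $\de$ times
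\begin{equation}\label{chain}
\frac{Z^1(\xi,v)\,Z^2(u,\eta)}{1-\ep\de F^2_v(u,\eta)G^1_u(\xi,v)}.
\end{equation}
Put $u=v=0$, and evaluate $\alpha$ at $\tau_1$ and $\gamma$ at $\tau_2$. We find that
\begin{equation}\label{Lambda}
\Lambda=\alpha(\xi)+\gamma(\eta)-\log\big(1-\ep\de F^2_v(0,\eta)G^1_u(\xi,0)\big)\quad\text{is real.}
\end{equation}
The composition rule also shows that $a_l$ is holomorphic in $x$ and $b_k$ is holomorphic in $y$, with
\begin{equation}\label{der}
1+\sum_l\pa_xa_l\,v^l=e^{\gamma^F(v)},\qquad 1+\sum_k\pa_yb_k\,u^k=e^{\alpha^G(u)}.
\end{equation}

\subsection{The transitions are affine to second order}
Give $\alpha_i$ the weight $is$ and $\gamma_j$ the weight $jt$. For $k,l\ge2$, give $b_k$ the weight $ks+t$ and $a_l$ the weight $s+lt$. We call all of these the non-linear coefficients.

\begin{lem}\label{affine}
In suitable normal coordinates, all non-linear coefficients of weight at most $s+2t$ vanish, for every transition and both choices of $Z$.
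\end{lem}

\begin{proof}
We argue by induction on the weight $\kappa$, which runs through the numbers $is+jt$. Assume that the non-linear coefficients of smaller weight vanish and, if $\kappa>s+t$, that $a_1(\tau_2)b_1(\tau_1)$ is always real.

If $is=jt=\kappa$, multiplying $u$ or $v$ by $1+cu^iv^j$ gives new normal coordinates. Substitution in the cross form shows that the first change adds $-(i+1)cy^j$ to $\alpha_i^F$ and preserves $\alpha_i^G$. The second adds $(j+1)cy^j$ to $\alpha_i^G$ and preserves $\alpha_i^F$. Neither affects the $\alpha$ and $b$ of index less than $i$, or the $\gamma$ and $a$ of index less than $j$. In particular the inductive hypothesis is preserved.

\medskip

\no{\it Case 1: $\kappa=s=t$.} Here $\ep=\de$, and the coefficient $\alpha_1x+\gamma_1y$ of $\ep$ in $\Lambda$ is real. Taking two $\mathbb R$-independent values of $y$ shows that $\gamma_1$ is an $\mathbb R$-linear function of $x$. Likewise $\alpha_1$ is $\mathbb R$-linear in $y$. Hence $\alpha_1=cy+q\ov y$ and $\gamma_1=-cx+\ov q\,\ov x$, with constants depending on the choice of $Z$. The changes above reduce $c$ to zero for both choices.

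Suppose that $q\ne0$. The coefficient of $\ep^2$ in $\Lambda$ is
\[
\alpha_2x^2+\gamma_2y^2+\alpha_1a_1y+\gamma_1b_1x+a_1b_1
=\alpha_2x^2+\gamma_2y^2+AB-|qxy|^2,
\]
where $A=a_1+\ov q|x|^2$ and $B=b_1+q|y|^2$. Consider functions of $\tau_2$ modulo the span of $x^2,\ov x^2$, and functions of $\tau_1$ modulo the span of $y^2,\ov y^2$. In the tensor product of these quotients, $A\otimes B=\ov A\otimes\ov B$. The class of $A$ is not zero, because $\ov\pa_xA=\ov qx$ is not a multiple of $\ov x$. The same holds for $B$. Therefore
\[
\ov A=eA+e'x^2+e''\ov x^2,\qquad|e|=1,
\]
and $B$ satisfies a similar relation. If $Z=F_u$, then $\pa_xA=2\ov q\,\ov x$ by \eqref{der}. Applying $\pa_x$ to the relation gives $q\ov x=2e\ov q\,\ov x+2e'x$. Thus $|q|=2|q|$, a contradiction. If $Z=G_v$, argue in the same way with $B$ and $\pa_y$. So $\alpha_1=\gamma_1=0$.

\medskip

\no{\it Case 2: all other weights.} By the inductive hypothesis,
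\[
\Lambda=-\log(1-\ep\de a_1b_1)+e^{-n\kappa}E+o(e^{-n\kappa}),
\]
\[
E=\alpha_ix^i+\gamma_jy^j+kb_ka_1x^{k-1}+la_lb_1y^{l-1},
\]
where only those of $\alpha_i,\gamma_j,b_k,a_l$ that have weight $\kappa$ occur. So $E$ is real if $\kappa\ne s+t$, and $E+a_1b_1$ is real if $\kappa=s+t$. By \eqref{der} and the inductive hypothesis, each $a$ occurring in this real expression has zero $x$-derivative, and each $b$ has zero $y$-derivative.

If $\gamma_j$ occurs, it is holomorphic in $x$. Indeed, put $u=0$ in \eqref{chain}. The first factor is $Z^1(\ep x,v)+o(\ep)$, the denominator is $1+o(\ep)$, and the second factor is constant up to $O(\de^j)$. This is $o(\ep)$, since $jt>s$ outside Case 1.

Differentiating the real expression in $x$, we obtain
\[
i\alpha_ix^{i-1}+k(k-1)b_ka_1x^{k-2}=-(\pa_x\gamma_j)\,y^j.
\]
When both terms on the left occur we have $i>k$. By \eqref{indep}, those of the functions $x^{i-1}$, $a_1x^{k-2}$ that occur are linearly independent. Hence $\alpha_i$ and $b_k$ are constant multiples of $y^j$, and they vanish if $\gamma_j$ does not occur. As $\pa_yb_k=0$, we get $b_k=0$. The coordinate changes above make $\alpha_i=0$ for both choices of $Z$.

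In the new coordinates, differentiate in $y$:
\[
j\gamma_jy^{j-1}+l(l-1)a_lb_1y^{l-2}=0.
\]
By \eqref{indep} again, $\gamma_j=a_l=0$. So $E=0$, and if $\kappa=s+t$ then $a_1b_1$ is real. This completes the induction.
\end{proof}

\subsection{An invariant affine structure}
By Lemma \ref{affine} all second derivatives of $F$ and $G$ vanish at $0$. So every transition has zero second derivative at its base point. Also, $f$ has zero second derivative at the points of the axes. The flat connection of the chart, restricted to the axes and transported by $f$, therefore defines a separately holomorphic section of the bundle of torsion-free connections on $TX$.

This section is tame. Indeed, the $j$-th plaque is reached by $O(\log(j+2))$ applications of $f^{\pm m}$, each acting on Christoffel symbols by an affine map with bounded coefficients. Proposition \ref{local} extends it to a holomorphic connection $\nabla$ on $U$. Since $W^u$ and $W^s$ are sets of uniqueness,
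\begin{equation}\label{inv}
f^n\text{ preserves }\nabla\text{ near }z\quad\text{whenever }z,\,f^n(z)\in U\cap(W^u\cup W^s).
\end{equation}

\begin{lem}
The connection $\nabla$ is flat.
\end{lem}

\begin{proof}
The curve $\z\mapsto(\z,0)$ is a geodesic. By equivariance so is $\z\mapsto f^n\tau(x+\ep F_u(0)\z,0)$, for small $\z$. As $\alpha_i^F=0$ for $is\le t$, the second curve is
\[
\z\mapsto(\z,\de y)+o(\de).
\]
So $\pa_v$ is a Jacobi field along the $u$-axis. It is also parallel there, and the Jacobi equation shows that the curvature endomorphism $R(\pa_u,\pa_v)$ kills $\pa_u$ along this axis. By \eqref{inv} it kills the tangent of $W^u$ throughout $W^u\cap U$. In the same way it kills the tangent of $W^s$. It therefore vanishes on $H\cap U$, and hence identically.
\end{proof}

\subsection{Continuation of the affine chart}
We now finish the proof of Proposition \ref{real}. Let $(u,v)$ be affine coordinates for $\nabla$ at $p$, in which $f$ is the linear map $L=(\la u,\mu v)$. Let $\Phi$ be the inverse of this chart. The equation $\Phi L=f\Phi$ extends $\Phi$ as a local biholomorphism to
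\[
N_R=\{|u||v|^{s/t}<R\}\subset\C^2
\]
for small $R$. It maps the $u$-axis bijectively onto $W^u$. From now on let $R\le\infty$ be the largest number for which $\Phi$ extends meromorphically to $N_R$.

By Corollary \ref{nofield} there is a point $(0,y)\in H$ near $p$ where the slope $b$ of $W^u$ is not zero. Write $\Phi(0,y)=\Phi(x,0)$. By \eqref{inv} there is an affine map $M$, taking $(0,y)$ to $(x,0)$, such that $\Phi=\Phi\circ M$ near $(0,y)$. It takes the line $\ell=\{v=y+bu\}$ to the $u$-axis, so $\Phi\circ M$ is holomorphic near all of $\ell$. Let $\Omega$ be the component of $\ell\cap N_R$ containing $(0,y)$. Then $\Phi=\Phi\circ M$ near $\Omega$.

The point $(-y/b,0)$ is not in $\Omega$. Otherwise $\Phi$, which is locally biholomorphic there, would map $\ell$ and the $u$-axis to two transverse branches of $W^u$. Hence $R<\infty$, and $\Omega$ is a bounded domain on which $v\ne0$. It is simply connected by the maximum principle. A branch of $uv^{s/t}$ maps $\Omega$ properly onto the disc of radius $R$. The hypersurface $\pa N_R$ is foliated by the complex curves $uv^{s/t}=\mathrm{const}$, and it follows that each of these meets $\pa\Omega$. Near a point of $\pa\Omega$, the map $\Phi\circ M$ extends $\Phi$ across $\pa N_R$.

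Such an extension propagates along the curve. To see this, take local coordinates in which $N_R=\{\operatorname{Im}z_2>0\}$, and fix a small $\eta>0$. Let $r(z_1)\ge\eta$ be the radius of meromorphy of $\Phi$ in the variable $z_2$ about $(z_1,i\eta)$. By the theorem of Hartogs and Levi (see \cite[Chapter 1]{Siu}), $\log r$ is superharmonic. So $r>\eta$ at one point implies $r>\eta$ everywhere.

Thus $\Phi$ extends meromorphically across every point of $\pa N_R$. The quotient of $\pa N_R$ by $L$ is compact, so the functional equation extends $\Phi$ to $N_{R'}$ for some $R'>R$. This contradiction proves Proposition \ref{real}.\qed

\section{Proofs of Theorems \ref{A} and \ref{B}}

\subsection{Proof of Theorem \ref{A}}
We first show that $h$ is complex on $H^u$ or on $H^s$, possibly after replacing $\ti X$ by its complex conjugate. This is clear if $h^u$ or $h^s$ is $\C$-linear or $\C$-antilinear.

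Otherwise, at each point of $H$, the restrictions of $Dh$ to the tangents of $W^u$ and $W^s$ both have the form $\z\mapsto a\z+b\ov\z$ with $ab\ne0$. By continuity the same holds on the eigendirections of the saddles in \eqref{mult}, for large $n$. If such a map conjugates multiplication by $m$ to multiplication by $\ti m$, then $m=\ti m=\ov m$. So the hypotheses of Proposition \ref{real} hold, and $H^u$ is collinear. On a real line every $\mathbb R$-linear map agrees with a $\C$-linear one, so $h$ is complex on $H^u$.

By Lemma \ref{both} and Corollary \ref{conj}, $h$ agrees on $J$ with a birational map $\Psi$. We passed to an iterate to construct it. But for the original maps, $\Psi\circ f$ and $\ti f\circ\Psi$ agree on $J$ outside a finite set, and $J$ is Zariski dense by (a). So they are equal.\qed

\subsection{Proof of Theorem \ref{B}}
Assume (i). By (b) we may choose $p$ in the given open set, and Proposition \ref{real} shows that $H^u$ and $H^s$ are collinear.

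Assume (ii), and choose $p$ in the given part of $J$. The tangent space of the hypersurface at $p$ cannot contain both eigendirections. Say it meets the unstable one in a real line. For $\z\in H^u$ and large $n$, the points $\psi^u(\la^{-n}\z)$ lie on the hypersurface. Letting $n\to\infty$ with $\arg\la^n\to0$, we see that $(\psi^u)'(0)\z$ belongs to that line. So $H^u$ is collinear, and by Lemma \ref{both} so is $H^s$.

In either case Corollary \ref{conj} applies to the identity map $X\to\ov X$. It gives an antiholomorphic birational self-map $\sigma$ of $X$ that fixes the points of $J$ where it is defined. As $J$ is invariant and Zariski dense, $\sigma^2$ is the identity and $\sigma$ commutes with the original $f$. The graph of $\sigma$ in $X\times\ov X$ is preserved by $(f,f)$ and by the antiholomorphic exchange of the two factors. Both maps lift to its minimal resolution, which is obtained from $X$ by blowing up periodic orbits. The lifted involution fixes the support of the measure of maximal entropy, since this measure charges no curve. This proves (iii).

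Conversely, assume (iii). Take a small open set that meets $J$ and avoids the periodic curves and the centres of the blow-ups. In it $J$ lies in a smooth real surface, which gives (ii). By (b) every saddle in this set belongs to $J$, and is thus a real point. The derivative of its return map is then a real matrix whose eigenvalues have different moduli. These eigenvalues are real, which gives (i).\qed

\end{document}
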